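\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1. }}
\newcommand{\stp}[1]{\medskip\noindent{\em #1} }
\begin{document}
\title{Discretely self-similar blow-up for Euler's equations\\ with profiles of any finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

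\begin{abstract}
For every $N$ we construct exactly discretely self-similar blow-up solutions of the unforced incompressible Euler equations in $\R^3$ whose profiles are of class $C^N$ and have velocity gradient tending to zero at infinity. All sufficiently large similarity exponents occur. The vorticity decays at the critical rate, so the decay hypothesis in Chae's Liouville theorem for such profiles cannot be relaxed. The solutions are fixed points of a renormalization map built from localized Kelvin waves.\\
\ \\
\noindent{\bf AMS Subject Classification Number:} 35Q31, 35B44, 76B03\\
\noindent{\bf keywords:} Euler equations, discretely self-similar solution, Type I blow-up, Kelvin waves
\end{abstract}

\section{The main theorems}

We study the incompressible Euler equations in $\R^3$,
$$(E)\qquad \partial_tv+v\cdot\nabla v=-\nabla p,\qquad \operatorname{div}v=0.$$
Finite time blow-up from smooth data was established recently \cite{oa,abc} (see \cite{zh} for an exposition). The frequencies in those constructions grow faster than geometrically, and no scaling symmetry is present. An older question is whether (E) has regular solutions whose blow-up is exactly self-similar, or discretely self-similar. Such solutions have been excluded under various conditions on the profile or the exponent \cite{cha,cs,ct,xue,cw,civ}. On the constructive side, Elgindi \cite{el} found self-similar solutions with $C^{1,\kappa}$ velocity for small $\kappa$. Chen \cite{chen} and Shao, Wei, Zhang and Zhang \cite{swzz} reached every $\kappa<1/3$, and Chen and Hou \cite{ch} obtained smooth, nearly self-similar blow-up at a boundary. As far as we know, no nontrivial profile in $\R^3$ with differentiable vorticity and decaying gradient has been found, whether stationary or time periodic. In this paper we construct time periodic ones.

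Place the blow-up at $(x,t)=(0,0)$. For $\alpha>-1$ put $\gamma=1/(\alpha+1)$ and
\begin{equation}\label{ss}
v(x,t)=|t|^{\gamma-1}V(y,s),\qquad y=x/|t|^{\gamma},\qquad s=-\log|t|,\qquad t<0.
\end{equation}
Then (E) becomes
$$(SSE)_\alpha\qquad \partial_sV+\frac{\alpha}{\alpha+1}V+\frac1{\alpha+1}y\cdot\nabla V+V\cdot\nabla V=-\nabla P,\qquad\operatorname{div}V=0,$$
and $v$ is discretely self-similar when $V$ is periodic in $s$. Write $\Omega=\curl V$. Chae \cite[Theorem 1.1]{cha} proved that a periodic solution $V\in C^1_sC^2_y$ is constant in $y$ if $\nabla V=o(1)$ and $\Omega=O(|y|^{-k})$ at infinity for some $k>\alpha+1$. He asked how far the decay condition can be relaxed, with the aim of excluding this kind of blow-up altogether. Our main result is the following.

\begin{thm}\label{t1}
For every integer $N\ge2$ there is $\alpha_N\in(-1,0)$ such that, for every $\alpha\in(-1,\alpha_N)$, the system $(SSE)_\alpha$ has a time periodic solution $V\in C^1_sC^N_y(\R^{3+1})$ with the following properties. The derivatives $\nabla^jV$, $1\le j\le N$, are bounded,
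$$|\nabla V(y,s)|=o(1),\qquad|\Omega(y,s)|=O(|y|^{-(\alpha+1)})\qquad\mbox{as }|y|\to\infty,$$
uniformly in $s$, and $|\Omega(0,s)|$ is positive and not constant.
\end{thm}

\noindent{\em Remark 1.1.} Chae's theorem therefore fails at $k=\alpha+1$, even for $C^N$ profiles. Since $|\Omega(0,s)|$ varies, the profile is neither stationary nor a rigidly rotating one.

\smallskip
\noindent{\em Remark 1.2.} We do not obtain $C^\infty$ profiles, and our $\alpha_N$ tends to $-1$ as $N\to\infty$. As in the exact solutions of \cite{swzz}, the kinetic energy is infinite.

\medskip
By (\ref{ss}), Theorem \ref{t1} is a consequence of the following statement. For $\tau>0$ let
$$\cS v(x,t)=e^{(\gamma-1)\tau}v(e^{-\gamma\tau}x,e^{-\tau}t).$$

\begin{thm}\label{t2}
Let $N\ge2$ and let $\gamma$ be sufficiently large. There are $\tau>0$ and a classical solution $v=\cS v$ of (E) on $\R^3\times(-\infty,0)$, odd in $x$, such that $\nabla^jv\in C((-\infty,0);C_0(\R^3))$ for $1\le j\le N$ and
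$$|\curl v(x,t)|\le\frac{C}{|t|+|x|^{1/\gamma}},\qquad|\curl v(0,t)|\ge\frac1{C|t|}.$$
The function $|t||\curl v(0,t)|$ is not constant.
\end{thm}

The solution is a sum of thin wave packets nested at the origin. It is of class $C^N$ if a packet that is not yet active grows, in the time $s$, at a rate larger than about $N\gamma$. A shear of strength $Q$ that rotates at a fixed speed amplifies short waves at a rate proportional to $\sqrt Q$. In each period we create such a shear layer, keep it for a long time, and then cancel it. The rotation and stretching are supplied by a separate cascade of weak waves. The point is that the whole cycle can be run with $\gamma\ll\sqrt Q$.

The waves are those of Kelvin and Craik--Criminale \cite{cc}, and their use for short-wave instability goes back to \cite{fv,lh}. Building blow-up from layers at separated scales is due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cm,cmz}. Amplification by a rotating shear is the mechanism of \cite{oa,abc}, and truncating in frequency while carrying a residual also appears in \cite{abc}. The weak cascade is inspired by Elgindi's model \cite{el}, and the higher order corrections by Grenier's scheme \cite{gr}. What allows a fixed scaling ratio here is the stabilized cascade of Lemma \ref{engine}, together with Lemma \ref{bmo}, which shows that a layer with small BMO norm has only short-wave instabilities.

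\section{Proof of the main theorems}

Theorem \ref{t2} follows from three lemmas on linear flows and three on approximate solutions of (E). Throughout, $\rho=1+|t|$ and $\delta=1/10$, and $\beta>0$ is a small absolute constant fixed in the proof of Lemma \ref{engine}.

\subsection{Linear flows and their waves}

A {\em path} is a measurable trace-free matrix function $A(t)$, $t<0$. Its vorticity $\omega=\omega[A]$ is defined by $(A-A^T)Y=\omega\times Y$. We call $A$ an {\em Euler path} if $\dot\omega=A\omega$, that is, if $A(t)x$ solves (E). Solutions of $\dot Y=AY$ are {\em material vectors}. With $\hat k=k/|k|$, consider
\begin{equation}\label{wave}
\dot k=-A^Tk,\qquad\dot b=-(I-2\hat k\otimes\hat k)Ab.
\end{equation}
The product $k\cdot b$ is conserved, and $\varpi=k\times b$ satisfies
\begin{equation}\label{vort}
\dot\varpi=A\varpi+(k\cdot\omega)b-(k\cdot b)\omega.
\end{equation}
A {\em wave} is a solution with $k\cdot b=0$, and its {\em output} is $b\otimes k=bk^T$. A wave of $A$ is also a wave of $A+a\,b\otimes k$ for any constant $a$, and the latter is an Euler path if $A$ is.

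Let $JY=e_3\times Y$ and $R^s=e^{\beta sJ}$. The {\em form} of $A$ is $\cA(s)=|t|R^{-s}A(t)R^s$, where $t=-e^{-s}$. Script letters denote forms. When the variable is $s$, vectors are written in the rotating frame, and $b,\omega,\varpi$ are multiplied by $|t|$. Thus
$$Y'=(\cA-\beta J)Y,\qquad k'=-(\cA-\beta J)^Tk,\qquad b'=-b-\beta Jb-(I-2\hat k\otimes\hat k)\cA b.$$
The path $\cT_\zeta A=e^\zeta R^\zeta A(e^\zeta t)R^{-\zeta}$ has the form $\cA(s-\zeta)$, and $\cD A=\partial_\zeta\cT_\zeta A|_{\zeta=0}$ has the form $-\cA'$. Our model forms are
$$\cM(q,\eta)=\begin{pmatrix}\delta-2&q+\beta&0\\ \beta&1-\delta+\eta&0\\0&0&1-\eta\end{pmatrix},\qquad\cM(q)=\cM(q,0).$$
Their vorticity is $-qe_3$, and $\cM-\beta J$ is upper triangular. The constant form $\cM(q)$ is Euler. Put
$$\sigma(q)=\sqrt{2\beta q},\qquad I_Q=\{\cM(q):0\le q\le Q\},\qquad\Sigma_Q=\{k:|(Q^2k_1,k_2)|\le Q^{-5}|k_3|\}.$$

If $\cA e_1=(\delta-2)e_1+\beta e_2$, the condition $k_1=0$ is preserved, and such a wave satisfies, with $Z=\varpi_1$,
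\begin{equation}\label{coop}
b_1'=(1-\delta)b_1-\frac{k\cdot\omega}{|k|^2}Z,\qquad Z'=(\delta-3)Z+2\beta k_3b_1.
\end{equation}
For $\cA=\cM(q(s),\eta(s))$, in the variables $\vartheta=k_3/k_2$, $m=b_1k_2$ and $y=b_3k_3=\vartheta Z/(1+\vartheta^2)$, this reads
\begin{equation}\label{coop2}
\vartheta'=(2\eta-\delta)\vartheta,\qquad m'=-\eta m+qy,\qquad Z'=(\delta-3)Z+2\beta\vartheta m.
\end{equation}

\begin{lem}\label{shear}
Let $Q$ be large, let $\dist(\cA,I_Q)\le4Q^{-10}$ on an interval, and let $s'<s$ lie in it.
\begin{itemize}
\item[(i)] Between $s'$ and $s$, the lengths of material vectors and of $k$ change by a factor at most $C_Qe^{(2-0.9\delta)(s-s')}$. The cone $\Sigma_Q$ is backward invariant, and in it $k_3'/k_3=-1+O(Q^{-9})$.
\item[(ii)] Every solution of (\ref{wave}) satisfies $|b(s)|\le C_Qe^{(\sigma(Q)+C)(s-s')}|b(s')|$.
\item[(iii)] Suppose $|\cA-\cM(Q)|\le4Q^{-10}$ and $k\in\Sigma_Q$. Then the cone of waves with $b_1b_2<0$ is forward invariant. In it $|b(s)|\ge C_Q^{-1}e^{(\sigma(Q)-C)(s-s')}|b(s')|$, and the angle between two waves is at most $C_Qe^{-\sigma(Q)(s-s')}$.
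\end{itemize}
Here $C$ is absolute.
\end{lem}

A wave with $b_1b_2<0$ for all very negative $s$ is called {\em growing}. Fix large numbers $q_*<Q$. For the constant form $\cM(q)$, take the growing wave with $k=(0,e^{(\delta-1)s},e^{-s})$. By (\ref{coop2}), $m$ is monotone and bounded, and $Z=O(e^{-\delta s})$. So the output tends to $m(\infty)e_1\otimes e_2$ with $m(\infty)\ne0$. Let $\Gamma^+$ be this output for $q=q_*$, normalized by $m(\infty)=Q-q_*$. Let $\Gamma^-$ be the one for $q=Q$, normalized by $m(\infty)=q_*-Q$. The Euler forms
$$\cA^+=\cM(q_*)+\Gamma^+,\qquad\cA^-=\cM(Q)+\Gamma^-$$
lead from $\cM(q_*)$ to $\cM(Q)$ and back.

\begin{lem}\label{past}
There are $t_1,\nu_1>0$, depending on $q_*$ and $Q$, such that $\cA^\pm$ are within $Q^{-11}$ of their limits for $|s|\ge t_1$ and the following holds. Let $(-\infty,s_0]$ be divided alternately into {\em windows}, on which $\cA$ is within $\nu_1$ of a translate of $\cA^\pm|_{[-t_1,t_1]}$, and intervals, on which $\cA$ is within $4q^{-10}$ of the adjacent limit $\cM(q)$. Suppose that the intervals are sufficiently long, depending on $Q$. Suppose also that the last piece is an interval, with parameter $q$, and that $k(s_0)\in\Sigma_q$.
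\begin{itemize}
\item[(i)] There is a growing wave with this $k$, unique up to a factor. It satisfies Lemma \ref{shear}(iii) on each interval, and $|b|$ changes by a factor at most $C_Q$ on each window.
\item[(ii)] It belongs to a family of complex waves on $s\le s_0$, bounded by $2|b|$, which is holomorphic in $k(s_0)$ on a ball of radius $|k(s_0)|/C_q$ and real for real data.
\end{itemize}
\end{lem}

Let $B$ be a path with $\rho|B|$ bounded and $\cB(s)\to\cM(q_*)$ as $s\to-\infty$. Let $k_0$ be the value at $t=0$ of a solution $k$ whose direction tends to the $e_3$-axis as $s\to-\infty$. When $\sup\rho|A-B|+|k-k_0|$ is small, we write $O(A;k)$ for the output of the growing wave of $A$ with final values $k$ and $|b|=1$, the sign being fixed by $b_1k_3>0$ for very negative $s$.

In $\Sigma_{q_*}$ the direction of $k$ contracts backward and the direction of $b$ contracts forward. By the implicit function theorem in spaces of bounded functions, both depend smoothly on $(A,k)$. The function $\log|b|$ is then obtained by integration. Hence, for large $q_*$, the map $O$ is smooth into the space $\mathcal Z$ with norm $\sup\rho^{11}|\cdot|$. The forward contraction rate exceeds $1$, so the derivative $D_AO$ extends to an operator $L^\infty\to\mathcal Z$ that depends continuously on $(A,k)$.

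\begin{lem}\label{engine}
For every large $q_*$ there are a smooth bounded Euler path $B$ with $\cB(s)=\cM(q_*)+O(e^{10s})$ as $s\to-\infty$, and finitely many vectors $k_j$ as above, constants $a_j$ and functionals $\ell_j(E)=\int\phi_j:E\,dt$ with $\phi_j\in C_c^\infty(-\infty,0)$, with the following properties. The equation
\begin{equation}\label{casc}
\partial_\zeta A=\sum_j\big(a_j+\ell_j(\cT_{-\zeta}A-B)\big)\,e^\zeta O(A;R^\zeta k_j)
\end{equation}
has the solution $A=\cT_\zeta B$. The propagator of its linearization from $\zeta'$ to $\zeta\ge\zeta'$ has norm at most $Ce^{(\zeta-\zeta')/2}$ on $L^\infty(-\infty,0)$.
\end{lem}

\noindent{\em Remark 2.1.} The size of $\cT_\zeta B$ is $e^\zeta$, so relative errors in (\ref{casc}) decay like $e^{-\zeta/2}$.

\pf{Lemma \ref{shear}}
Use the variables $(Q^{-2}Y_1,Y_2,Y_3)$ and $(Q^2k_1,k_2,k_3)$. In them $\cA-\beta J=\operatorname{diag}(\delta-2,1-\delta,1)+O(Q^{-1})$, and the entries coupling the third coordinate to the others are $O(Q^{-8})$. Hence $r=|(Q^2k_1,k_2)|/|k_3|$ satisfies $r'\ge\delta r/2$ when $Q^{-5}\le r\le Q^5$. This gives (i). It also shows that $r$ spends a time $O(\log Q)$ in that range, between a stay in $\Sigma_Q$ and a stay in $\{r\ge Q^5\}$.

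When $r\ge Q^5$ we have $|k\cdot\omega|\le CQ^{-2}|k|$. By (\ref{vort}), $b$ then grows at an absolute rate, up to a factor $C_Q$. In $\Sigma_Q$ we have, up to errors $O(Q^{-4})|b|$,
$$b_1'=(1-\delta)b_1-qb_2,\qquad b_2'=-2\beta b_1+(\delta-2)b_2,\qquad b_3'=0,\qquad q=q(s)\in[0,Q].$$
The norm $|(\sqrt{2\beta/Q}\,b_1,b_2,b_3)|$ therefore grows at a rate at most $\sigma(Q)+C$. This proves (ii). If $q=Q$, then $p_\pm=\sqrt{2\beta/Q}\,b_1\mp b_2$ satisfy $p_\pm'=\pm\sigma(Q)p_\pm+O(|p|)$. The cone in (iii) is $|p_-|<|p_+|$, and (iii) follows. $\square$

\pf{Lemma \ref{past}}
(i) Let $(k,b)$ be the wave of $\cM(q)$ that defines $\Gamma^\pm$, and put $a=(m(\infty)-m)/q$, so that $a'=-b_3k_3$. Then $\tilde k=e^{-s}e_3+ak$ solves the $k$-equation of $\cA^\pm$. Since $a=O(e^{-2\delta s})$, its direction tends to $e_3$ at both ends. Moreover $\tilde k_1=0$ and $e^s\tilde k_3=1+a\ge q_*/Q$. The quantity $e^s\tilde k\cdot\omega$ is a negative constant. Thus (\ref{coop}) has positive off-diagonal coefficients along $\tilde k$. The cone $b_1Z>0$, which is the cone $b_1b_2<0$, is then strictly forward invariant.

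Fix $t'$ so that, for $|s|\ge t'$, $\tilde k$ is well inside the relevant cone $\Sigma$ and $\cA^\pm$ is within $Q^{-11}$ of its limits. Directions in $\Sigma$ approach each other backward in time. So if $t_1$ is large and $\nu_1$ is small, any $k$ that lies in $\Sigma$ at the end of a window is as close as we wish to $\tilde k$ in direction on $[-t',t']$. Consequently $k$ stays in the cones $\Sigma$ on all the intervals, and $b_1b_2<0$ is forward invariant throughout. Nested cones give existence, and Lemma \ref{shear}(iii) gives uniqueness.

(ii) In an orthonormal frame adapted to $b$ and $k$, the $b$-equation (\ref{wave}) is triangular, with diagonal solutions $|b|$, $(|b||k|)^{-1}$ and $|k|^{-1}$. The first dominates exponentially, so the propagator $\Phi$ of this equation obeys $\|\Phi(s,s')\|\le C_Q|b(s)|/|b(s')|$.

Let $\tilde k$ be a complex solution with $|\tilde k(s_0)-k(s_0)|\le\mu|k(s_0)|$. The product $\tilde k\times k$ is a material vector, so Lemma \ref{shear}(i) gives $|\tilde k\times k|/|k|^2\le C_Q\mu e^{\delta(s-s_0)/2}$. The factors lost on the windows are absorbed by the long intervals. Writing $\tilde k=\lambda k+k^\perp$, we have $|\lambda'|\le C|\cA||k^\perp|/|k|$, so $\lambda$ stays near $1$. Hence the coefficient matrices for $\tilde k$ and $k$ differ by a matrix $\Delta$ with $|\Delta|\le C_Q\mu e^{\delta(s-s_0)/2}$. The Volterra equation $\tilde b=b+\int_{-\infty}^s\Phi\Delta\tilde b\,ds'$ defines the family. It satisfies $\tilde k\cdot\tilde b=0$, since this product tends to zero backward and is conserved in physical variables. On the last interval all constants are $C_q$, and before it the exponential factor absorbs $C_Q$. $\square$

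\pf{Lemma \ref{engine}}
Call a path {\em mirror symmetric} if it commutes with $\operatorname{diag}(1,1,-1)$. In this proof $C$ may depend on $q_*$. We choose $\ep$ small, then $\ep_0\ll\ep$, then $T$ large.

\stp{(A) From $\cM(q_*)$ to an irrotational form.}
Consider two mirror image growing waves with $k=(0,1,\pm1)$ at $s=0$, $m>0$ and amplitude $\ep_0$. We solve $-\cA'=$ (sum of their outputs) with $\cA(-\infty)=\cM(q_*)$. On $s\le0$ this is a contraction. The solution is $\cA^0=\cM(q,\eta)$, where $q'=-2m$, $\eta'=2y$ and (\ref{coop2}) holds. These equations imply $2m=\eta q$.

For $s\ge0$, as long as $\eta\le\delta/4$, we have $\vartheta\le e^{-\delta s/2}$ and $(m+Z)'\le C\vartheta(m+Z)$. So the outputs and $\eta$ stay below $C\ep_0$ for all $s$. The function $\eta$ increases to some $\eta_\infty>0$, and $q'=-\eta q$. Hence $\cA^0\to\cM(0,\eta_\infty)$, and the outputs tend to zero as $s\to\infty$.

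\stp{(B) Waves near $I_{q_*}$.}
Let $\cA$ be mirror symmetric and within $C\ep$ of $I_{q_*}$ on $s\le0$. Write
$$k=\kappa(\xi_1,\cos\xi_2,\sin\xi_2),\qquad\xi_3=Z/(\kappa b_1),\qquad\xi_4=\log(\kappa b_1).$$
The output is $e^{\xi_4}$ times a smooth function of $(\xi_1,\xi_2,\xi_3)$. For $\cA=\cM(q)$ and $\xi_1=0$, with $a=1-\delta\cos^2\xi_2$, we find from (\ref{coop})
\begin{gather*}
\xi_1'=0,\qquad\partial_{\xi_1}\xi_1'=a+2-\delta,\qquad\xi_2'=-\delta\sin\xi_2\cos\xi_2,\\
\xi_3'=2\beta\sin\xi_2+(\delta-3-\xi_4')\xi_3,\qquad\xi_4'=1-\delta-a+q\xi_3\sin\xi_2.
\end{gather*}
Prescribe at $s=0$ the values $|\xi_1|\le\ep^{1/2}$, $\xi_2\in(0,\pi)$ and $\xi_4$. The first two conditions persist backward, the second by mirror symmetry. The interval $-\ep^{1/4}\le\xi_3\le1$ is forward invariant and contracted. So there is a unique wave with these data and with $\xi_3$ in this interval. It has $\xi_4'\ge-0.2$. If $\cA\to\cM(q_*)$ as $s\to-\infty$, then $\xi_2\to\pi/2$ and the wave is growing.

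Along such a wave the linearized system is triangular up to $O(\ep^{1/2})$. Its diagonal entries are, in order, at least $2.7$, in $[-0.2,0.2]$, at most $-2.7$, and $0$. Therefore:
\begin{quote}
$(*)$ For a forcing $O(e^{\mu s})$, the linearized system has a unique solution $O(e^{\mu s})$ on $s\le0$, with a uniform bound. At $s=0$ one prescribes $\xi_1$ if $\mu=1,2$, and $\xi_1,\xi_2,\xi_4$ if $\mu=-\frac14,-1$.
\end{quote}
By $(*)$ and contraction, a wave with $\xi_1(0)=0$ has, for each small value of $\xi_1(0)$, a unique partner whose $\xi$ differs from its own by $O(e^{2s})$. We call the difference of the two outputs a {\em pair}. Its form is $O(e^{1.8s})$.

\stp{(C) Pairs are dense.}
Let $A^\infty$ have the constant form $\cM(0,\eta_\infty)$. Put $\bar A=A^\infty\circ\phi$, where $\phi$ is smooth, $\phi(t)=t$ for $t\le-1$, and $-1\le\phi\le-\frac12$ on $[-1,0]$. Let $\mathcal E$ be the set of symmetric, mirror symmetric paths $E$ with $|E|\le\ep\rho^{-2}$. It is convex and weak-$*$ compact. We claim that, for $A=\bar A+E$, the pairs span a dense subspace of the space $\mathcal C$ of continuous symmetric paths $H$ on $t\le0$ with $\rho^2|H|\to0$, normed by $\sup\rho^2|H|$.

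The $k$-equation has a solution $n=O(|t|^{-1.8})$. Its direction is close to $e_1$, in the rotating frame for $t\le-1$ and in the fixed frame on $[-1,0]$. Since $\omega=0$ and $k\times n$ is material, $b=n-(n\cdot\hat k)\hat k$ is a wave. By uniqueness these are the waves of (B), and the partners of $k$ are the $k+\lambda n$ with $\lambda$ small.

Let $z(t)$ be the root of $(k+zn)\cdot(k+zn)=0$ in the upper half plane, and let $\psi=k+zn$. As a function of $\lambda$, the output is rational and bounded at infinity, with residue $-\frac12\psi\otimes\psi$ at $z$. Thus the pair equals
$$\sum_{j\ge1}\lambda^j\operatorname{Re}\big(z^{-j-1}\psi\otimes\psi\big).$$
Suppose a measure $\mu\in\mathcal C^*$ annihilates all pairs. Then $\operatorname{Re}\int z^{-j}\,d\tilde\mu=0$ for all $j\ge0$, where $d\tilde\mu=z^{-2}\psi\cdot d\mu\,\psi$ is a finite measure. For small $\beta$ and $\ep$,
$$\frac d{dt}\log|z|=\hat n\cdot A\hat n-\hat k\cdot A\hat k<0,$$
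and $|z|\to\infty$ as $t\to-\infty$. So the points $1/z$, $1/\bar z$ and $0$ form a Jordan arc. Polynomials are dense in the continuous functions on a Jordan arc \cite{wa}, and hence $\tilde\mu=0$. Now let $k$ run through a countable dense set of admissible data. The density of $\mu$, viewed as a quadratic form, vanishes at infinitely many points of the conic $\psi\cdot\psi=0$. It is therefore a multiple of $I$. Being trace-free, it is zero, and the claim follows.

\stp{(D) The path $B$.}
For $E\in\mathcal E$ define a mirror symmetric Euler path $A^{T,E}$ as follows. Its symmetric part is $E$ plus a reference path, which is $\bar A$ for $s>0$ and has the form $\sym\cA^0(s+T)$ for $s\le0$. Its vorticity solves $\dot\omega_3=A_{33}\omega_3$, with form tending to $-q_*e_3$ as $s\to-\infty$. Put $A^{\infty,E}=\bar A+E$. By uniqueness and the uniform bounds in (B), a pair with given data at $s=0$ depends continuously on $(T,E)$, up to $T=\infty$, in the norm $\sup\rho^2|\cdot|$.

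By $(*)$ with $\mu=1$, the two waves of (A), shifted by $T$, persist for $A^{T,E}$ with $\xi_1(0)=0$. The sum $O^0$ of their outputs has the form $-(\cA^0)'(s+T)+O(\ep_0\ep e^s)$ on $s\le0$. On $-1\le t\le0$ it tends to zero as $T\to\infty$.

Let $H_0=\cD\bar A$. Fix mirror symmetric $H_1,H_2,H_3\in\mathcal C$ such that the $\int\mathcal H_i\,ds$ form a basis of the symmetric, mirror symmetric, trace-free matrices. By (C), symmetrization and a partition of unity on $\mathcal E$, there are combinations $\tilde H_i$ of finitely many pairs and their mirror images such that $|\tilde H_i-H_i|\le\ep_0\ep\rho^{-2}$ for all $E$ and all large $T$. Their coefficients depend continuously on $E$. Put
$$O=O^0+\tilde H_0+\sum_{i=1}^3\theta_i\tilde H_i,\qquad\mbox{with $\theta$ determined by }\int_\R\sym\mathcal O\,ds=\sym\cM(q_*).$$
Then $|\theta|\le C\ep_0\ep$ for large $T$. The form $\int_s^\infty\sym\mathcal O$ differs from the reference by at most $C\ep_0\ep e^{-|s|}$. This difference defines a continuous map of $\mathcal E$ into itself. Let $E$ be a fixed point and put $B=A^{T,E}$.

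By construction $\sym(\cD B-O)=0$. By (\ref{vort}), the third components of the vorticities of $\mathcal O$ and of $-\cB'$ both solve $f'=(\cB_{33}-1)f+\mathcal O_{33}\omega_3$. Both tend to zero at $-\infty$, while $\omega_3\to-q_*$, so they agree. Hence $\cD B=O=\sum a_jO(B;k_j)$. This gives the solution $\cT_\zeta B$ of (\ref{casc}), the smoothness of $B$, and the rate $e^{10s}$.

\stp{(E) The feedback.}
Let $T\to\infty$ along a sequence on which $E$ and the coefficients converge. The limit $B^\infty$ is irrotational, and $\cD B^\infty$ is a combination of pairs within $\ep\rho^{-2}$ of $\cD\bar A$. Put $\mathcal R^T=\sum a_jD_AO(B;k_j)$, and let $F$ be any path with $\|F\|_\infty\le1$. The form of $F$ is $O(e^{-s})$, so by $(*)$ the variation of each $\xi$ is $O(e^{-s})$. The two waves of (A) thus contribute at most $C\ep_0$ to $\|\mathcal R^T\|$.

For the two members of a pair, the difference of the variations solves the linearized system with forcing $O(e^s)$. By $(*)$ it is $O(e^{-s/4})$. The pair therefore contributes $O(\rho^{-1/2})$ to $\mathcal R^TF$, uniformly in $T$. It follows that $\limsup\|\mathcal R^T-\mathcal R^\infty\|\le C\ep_0$, where $\mathcal R^\infty$ is the corresponding operator for the pairs of $B^\infty$. This operator is continuous from the weak-$*$ unit ball of $L^\infty$ into $C_0(-\infty,0]$.

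Linearizing (\ref{vort}) shows that the vorticity of $\mathcal R^\infty F$ solves
\begin{equation}\label{lv}
\dot\varpi=B^\infty\varpi+(\cD B^\infty)\,\omega[F].
\end{equation}
Let $\mathcal NF$ be the antisymmetric path whose vorticity is the bounded solution of (\ref{lv}) with $\varpi_2=\varpi_3=0$ at $t=0$. The vorticity of $(\mathcal R^\infty-\mathcal N)F$ is a bounded material vector. So it is orthogonal to $n$, and it is a combination of the vorticities $k\times n$ of two waves. By (C), $(\mathcal R^\infty-\mathcal N)F$ lies in the closed span of the outputs in $C_0$. The operator $\mathcal R^\infty-\mathcal N$ is continuous on the weak-$*$ ball. It is therefore a norm limit of finite sums $-\sum\ell_j(\cdot)O_j$ with smooth, compactly supported $\phi_j$. We add the waves of one such sum to our list, with $a_j=0$. Their outputs also converge in $L^\infty$ as $T\to\infty$.

After conjugation by $R^\zeta$, the linearization of (\ref{casc}) is thus as close as we wish in operator norm, for small $\beta,\ep,\ep_0$ and large $T$, to the equation $\partial_\zeta F=\cT_\zeta\mathcal N\cT_{-\zeta}F$ formed with $\beta=0$ and $B^\infty=\operatorname{diag}(\delta-2,1-\delta,1)/|\phi|$. In that equation the symmetric part of $F$ is constant. The increment $f=\omega[F^\zeta]-\omega[F^0]$ is the bounded solution of
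$$\dot f=(\cT_\zeta B^\infty)f+(\cT_\zeta B^\infty-B^\infty)\,\omega[F^0],\qquad f_2(0)=f_3(0)=0.$$
Both matrices are $O((|t|+e^{-\zeta})^{-1})$. Integrate $f_1$ from $-\infty$ and $f_2,f_3$ from $0$. This gives $\|f\|_\infty\le C\|F^0\|_\infty$, with $C$ absolute. The model propagator is therefore uniformly bounded, and Gronwall's inequality completes the proof. $\square$

\subsection{Approximate solutions}

All velocity fields below are odd and divergence free. Put $\Pi=\nabla\Delta^{-1}\operatorname{div}$, $\PP=I-\Pi$ and
$$\cL_uw=\partial_tw+u\cdot\nabla w+(I-2\Pi)(w\cdot\nabla u).$$
This is the linearized Euler operator, and $U(t,t')$ denotes its propagator on $L^2$.

\begin{lem}\label{bmo}
For each $H$ there is $\ep>0$ with the following property. Suppose that $0\le\chi(x)\le1$ and
$$\int_{t'}^t\|\nabla u\|_\infty\le H,\qquad\int_{t'}^t\|\chi\nabla u\|_{BMO}\le\ep,\qquad|x||\nabla\chi|\le\ep.$$
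Let $\Gamma$ be the supremum of $|b(t)|/|b(t')|$ over the solutions of (\ref{wave}), where $A$ is $\nabla u$ along any trajectory of $u$. Then
$$\|U(t,t')\|\le1+\max\Big\{\Gamma,\ \exp\int_{t'}^t\sup_{\{\chi\le1/2\}}|\nabla u|\Big\}.$$
\end{lem}

Fix an integer $M\ge20$. The constants $c$ and $D$ below are large and depend only on $M$. Let $G(t)\le\rho^{-4c}$ be a positive nondecreasing weight, and write $\rho'=\rho(t')$. We use the following terms.
\begin{itemize}
\item A pair $(u,e)$, consisting of a velocity and an error on $t\le0$, is {\em normalized} if both have spatial spectrum in $|\xi|\le\rho^5$ and $\|\nabla^2u\|_\infty\le\rho^{-3c}$. We put $[e]=\operatorname{ess\,sup}\rho^c\|e\|_2/G$.
\item {\em Adding} $w$ replaces $(u,e)$ by $(u+w,\ e+\cL_uw+\PP(w\cdot\nabla w))$. This leaves the {\em defect} $\curl(\partial_tu+u\cdot\nabla u-e)$ unchanged.
\item {\em Rescaling by $\Lambda$} replaces each field $f$ by $\Lambda f(x/\Lambda,t)$. It multiplies $[e]$ by $\Lambda^{5/2}$.
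\item $u$ is {\em $H$-regular} on an interval if, for $t'\le t$ in it, $\|\nabla u(t')\|_\infty\le H/\rho'$, the flow maps between $t'$ and $t$ have Lipschitz constants at most $H(\rho'/\rho)^3$, and $\|U(t,t')\|\le HG(t)/G(t')$. Here $H$ may depend on $t'$.
\end{itemize}

\begin{lem}\label{newton}
Let $K\ge2$, $\Lambda\ge K^D$ and $t_*\ge-\infty$. Let $(u,e)$ be normalized, with $[e]\le K^{-D}$ and $e$ supported in $t\ge t_*$. Suppose that every $\tilde u$ with $|\nabla(\tilde u-u)|\le(K\rho)^{-1}$ is $K$-regular on $t\ge t_*$. Then there is $w$, supported in $t\ge t_*$, with $|\nabla w|\le[e]^{1/2}G$, such that adding $w$ and rescaling by $\Lambda$ gives a normalized pair and multiplies $[e]$ by at most $\Lambda^{-M}$.
\end{lem}

\begin{lem}\label{packet}
Let $2\le2^L\le K$ and $\ep=K^{-D}$. Let $(u,e)$ be normalized, with $u$ being $K\rho'$-regular. Let $(k,b)$ be a wave of $\nabla u(0,\cdot)$ with $|k(0)|=1$. Suppose that it belongs to a family of waves that is holomorphic in $k(0)$ on a ball of radius $1/K$ and real for real data, with $|b|\le KG\rho^{C_1}$ for a given absolute constant $C_1$. Then there are a field $w$ and a function $f$, with $f(0,t)=1$, such that
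\begin{equation}\label{pk}
|\nabla w-f\,b\otimes k|\le\ep^{1/4}G\rho^{c/2},\qquad\dist(f,[0,1])+\|f(t)\|_{BMO}\le C/L.
\end{equation}
For $|x|\ge1$ the first bound also holds with $f$ replaced by $0$. Adding $w$ and rescaling by $\ep^{-5}$ gives a normalized pair. Its error is the rescaled $e$ plus a term of $L^2$ norm at most $\ep^MG\rho^{-2c}$.
\end{lem}

\noindent{\em Remark 2.2.} In both lemmas $w$ is continuous in $t$ with values in $H^\infty$, and the new Hessian is at most $\frac12\rho^{-3c}$.

\pf{Lemma \ref{bmo}}
Reparametrize time so that the interval is $[0,1]$ and $\|\nabla u\|_\infty\le H+1$. Let $F$ be the gradient of the flow and $\mathsf R=-i\nabla/|\nabla|$. In Lagrangian variables the equation is
\begin{equation}\label{lag}
\dot w=-(I-2\Pi_F)\dot FF^{-1}w,\qquad\Pi_F=S(S^*S)^{-1}S^*,\qquad S=F^{-T}\mathsf R.
\end{equation}
Up to an error $C_H/n$, its propagator is the product of the operators $I-(I-2\Pi_{F_j})(F_{j+1}F_j^{-1}-I)$, where $F_j=F(j/n)$. Replacing $\mathsf R$ by a unit vector and freezing the label gives, with the same error, the propagator of (\ref{wave}). Fix $n$ large.

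The flow is bi-Lipschitz, preserves volume and fixes the origin. So it changes $\chi$ by $O(\ep)$ and BMO norms by a bounded factor. Also, $F_j^{\pm1}$ is a Lipschitz function of $\nabla u$ along the trajectory, in the norm of $L^1_t$. Hence $\chi$ and $\chi F_j^{\pm1}$ have BMO norm $O(\ep)$. We use the bound $\|[f,\mathsf R]\|\le C\|f\|_{BMO}$ of \cite{crw}.

Suppose the lemma fails along a sequence with $\ep\to0$. Consider bounded sequences of operators modulo those tending to zero in norm, and in this $C^*$-algebra the subalgebra generated by $\chi$, $\mathsf R$ and the entries of the $F_j^{\pm1}$. There $\chi$ is central and $\chi[F_j^{\pm1},\mathsf R]=0$. It suffices to bound our product in each irreducible representation, where $\chi$ is a scalar.

If this scalar is nonzero, all generators commute and the representation is a character. It sends $\mathsf R$ to a unit vector and the $F_j$ to a joint limit of their values. The product then has norm at most $\limsup\Gamma+C_H/n$. If the scalar is zero, each multiplication operator has norm at most the upper limit of its supremum on $\{\chi\le1/4\}$. Since $\|I-2\Pi_F\|=1$, the product is bounded by the exponential in the statement, up to $C_H/n$. We may pass to a subsequence along which both terms of the maximum converge, and this gives a contradiction. $\square$

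\pf{Lemma \ref{newton}}
In this proof and the next, $C$ depends only on $M$, and $c\gg C$. We begin with two general estimates for a normalized $H$-regular $u$.

Let $t'\le t\le t''$, $\lambda=\rho'^5$ and $\hat H=2H\rho'/\rho(t'')$. Let $X$ be the flow that equals the identity at $t''$. Differentiating the variational equation and using Bernstein's inequality gives $|\nabla^jX^{\pm1}|\le\hat H^C\lambda^{j-1}$ on $[t',t'']$, for $j$ up to any fixed order. Derivatives in the labels commute with $\mathsf R$. So their $j$-fold commutators with the operators in (\ref{lag}) are bounded on $L^2$, with a loss $\hat H^C\lambda^j$. By Duhamel's formula and induction on the order,
\begin{equation}\label{com}
\|\Pi\|\le\hat H^C,\qquad\|U(t,t')\|\le\hat H^CG(t)/G(t')
\end{equation}
in the norms $\sum_{|a|\le m}\|\ell^a\partial^a(w\circ X)\|_2$, for any weights $0<\ell_1,\ell_2,\ell_3\le1/\lambda$.

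Next let $S_\Lambda$ be a smooth Fourier cut-off that equals $1$ on $|\xi|\le\Lambda\rho^5/4$ and $0$ on $|\xi|\ge\Lambda\rho^5/2$, where $\Lambda\ge100$. By the spectral condition on $u$ and the usual kernel estimate,
\begin{equation}\label{cut}
\|[\cL_u,S_\Lambda]r\|_2\le C(\|\nabla u\|_\infty+\rho^{-1})\,\|1_{|\xi|\ge\Lambda\rho^5/8}\,\hat r\|_2.
\end{equation}

Now put $r=-\int_{-\infty}^tU(t,t')e(t')\,dt'$ and $m=M+4$. By (\ref{com}) with $t''=t$,
$$\sum_{j\le m}\rho^{-5j}\|\nabla^jr\|_2\le K^C[e]G\rho^{1-c}.$$
Add $w=S_{\Lambda_0}r$. The new error is $[\cL_u,S_{\Lambda_0}]r+\PP(w\cdot\nabla w)$. By (\ref{cut}) and Sobolev's inequality, its size after rescaling by $\Lambda_0$ is at most
$$K^C\Lambda_0^{5/2}(\Lambda_0^{-m}+[e])[e].$$
This is at most $\Lambda_0^{-M}[e]$ if $K^{C+1}\le\Lambda_0\le K^{2C+2}$ and $D$ is large. We also have $|\nabla w|\le K^C[e]G\rho^{-c/2}$, so the new pair is normalized. Write $\Lambda$ as a power of such a $\Lambda_0$ and iterate. The corrections decrease geometrically, so the regularity hypothesis applies at every step. $\square$

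\pf{Lemma \ref{packet}}
Write $\lesssim$ for an inequality up to a factor $(K\rho)^C$. Rotate the axes so that $k(0)=e_3$, and put $\Theta=\operatorname{diag}(\ep^2,\ep^2,\ep^3)$. Let $X$ be the flow of $u$ with $X(\cdot,0)=\mathrm{id}$, and let $F(t)=\nabla X(0,t)$. Define
$$\|w\|_m=\ep^{-3}\|w\circ X\circ\Theta\|_{H^m}.$$
Then $\|\nabla w\|_\infty\lesssim\|w\|_3$ and $\|\nabla^mw\|_{L^2}\lesssim\ep^{-3m}\|w\|_m$.

\stp{(A) A bilinear estimate.}
In the coordinates $z$ given by $x=X(\Theta z)$, the field $w$ becomes the divergence free field $\tilde w=\Theta^{-1}(\nabla X)^{-1}w$. The $H^m$ norms of $\tilde w_1,\tilde w_2$ are $\lesssim\ep\|w\|_m$, and that of $\tilde w_3$ is $\lesssim\|w\|_m$. Hence $\|\partial_3\tilde w_3\|_{H^{m-1}}\lesssim\ep\|w\|_m$. From $\|g\|_\infty^2\le C\|g\|_{H^2}\|\partial_3g\|_{H^2}$ we obtain
\begin{equation}\label{null}
\|w\cdot\nabla w'\|_{m-3}\lesssim\ep^{1/2}\|w\|_m\|w'\|_m.
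\end{equation}

\stp{(B) The packet.}
Fix a real even $\psi$ with $\psi(0)=1$, whose Fourier transform is smooth and supported in $|\xi\mp e_3|\le\frac12$. Put $f_L(z)=L^{-1}\sum_{j=1}^L\psi(2^{-j}z)$. This function is within $C/L$ of the truncation of $1-L^{-1}\log_2|z|$ to $[0,1]$. The BMO norm of $\log|Tx|$ is bounded uniformly over invertible matrices $T$, since $|Tx|^2$ is a quadratic polynomial. So $f=f_L(z')$, where $z'=\Theta^{-1}F^{-1}x$, satisfies the second bound in (\ref{pk}).

Let $b^\xi$ be the member of our family whose final wave vector is $(\ep\xi_1/\xi_3,\ep\xi_2/\xi_3,1)$. With $f_L(z)=\int e^{i\xi\cdot z}\hat f_L\,d\xi$, define
$$W=\ep^3\int\frac{e^{i\xi\cdot z'}}{i\xi_3}\,b^\xi(t)\,\hat f_L(\xi)\,d\xi.$$
This field is real, odd and divergence free, and $\cL_{Ax}W=0$ for $A=\nabla u(0,t)$. By Cauchy's estimates, $\ep^{-3}W$ and $\nabla W$ are Schwartz functions of $z'$ with seminorms $\lesssim G$, and $|\nabla W-f\,b\otimes k|\lesssim\ep G$. For $|x|\ge1$ we have $|f|\lesssim\ep^2$.

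We have $|\nabla X(a)-F|\lesssim|a|$ and $|a|\lesssim|X(a)|$. So the volume preserving map $z\mapsto z'$ has derivatives $\lesssim1+|z'|$, and $\|W\|_m\lesssim G$. The field $u'=u-Ax$ and its $z'$-derivatives are $\lesssim\ep^4(1+|z'|)^2\rho^{-3c}$. Together with (\ref{null}), this shows that
$$g_0=\cL_uW+\PP(W\cdot\nabla W)=\PP(u'\cdot\nabla W+W\cdot\nabla u'+W\cdot\nabla W)$$
satisfies $\|g_0\|_m\lesssim\ep^{1/2}G\rho^{-3c}$ for every fixed $m$.

\stp{(C) Corrections.}
Starting from $w_0=W$, define
$$r_j=-\int_{-\infty}^tU(t,t')g_j\,dt',\qquad w_{j+1}=w_j+r_j,\qquad g_{j+1}=\PP(r_j\cdot\nabla w_{j+1}+w_j\cdot\nabla r_j).$$
Then $g_j=\cL_uw_j+\PP(w_j\cdot\nabla w_j)$. By (\ref{com}) with $t''=0$ and by (\ref{null}),
$$\|r_j\|_m+\|g_j\|_m\lesssim\ep^{(j+1)/2}G\rho^{-3c}.$$
Stop at $j=2M+30$, and put $r=w_j-W$ and $w=W+S_{\ep^{-4}}r$. The parts of $r$ and $\cL_ur$ at frequencies above $\ep^{-4}\rho^5/8$ have $H^1$ norm $\lesssim\ep^{m-4}G\rho^{-3c}$. Take $m=M+20$ and use (\ref{cut}). The error created by $w$ is then $\lesssim\ep^{M+15}G\rho^{-3c}$ in $L^2$. The spectrum of $w$ lies in $|\xi|\le\ep^{-4}\rho^5$. Rescaling by $\ep^{-5}$ gives all the assertions when $D$ is large. $\square$

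\subsection{The renormalization fixed point}

\pf{Theorem \ref{t2}}
We define a map that advances a pair $(u,e)$ by one period, and we find a fixed point of it.

\stp{(A) Constants.}
Let $M=50(N+1)$. Fix $q_*$ so large that Lemma \ref{engine} applies and $\sigma_*=\sigma(q_*)\ge10c$. We write $C_*$ for constants that depend only on these choices. Define $Q$ by
$$\sigma:=\sigma(Q)=(N+1)\gamma.$$
Large $\gamma$ thus means that $Q$ is large compared with every $C_*$. We then choose $t_0$, $K_*$, $\zeta_*$ and $\tau\in(2\pi/\beta)\mathbb Z$, each large compared with everything before it. The symbol $o(1)$ refers to $t_0\to\infty$ with $Q$ fixed. Put
$$\nu_0=Q^{-20},\qquad\nu(\zeta)=\min\big\{\nu_0,\ e^{(\min(\zeta,\tau-\zeta)-3t_0)/4}\big\}.$$
Working at {\em level} $\zeta\in[0,\tau]$ means using $e^{-\zeta}$ as the unit of time, so that $\rho=1+e^\zeta|t|$, together with the weight
$$G_\zeta=\rho^{-\sigma_*-C_0}(1+|t|)^{\sigma_*-\sigma}.$$
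Here $C_0$ is a large absolute constant. The unit of length shrinks with each rescaling. We write $\cA(x,s)$ for the form of $\nabla u(x,\cdot)$ in the original units, and $A=\nabla u(0,\cdot)$.

\stp{(B) One period.}
We start from a normalized pair at level $0$ with $[e]\le K_*^{-D}$. To {\em insert} a wave with constant $K$ means to put $\ep=K^{-D}$, apply Lemma \ref{newton} with $\Lambda=\ep^{-2}$, and apply Lemma \ref{packet} to the wave of the corrected path. This multiplies the unit of length by $\ep^7$ and leaves $[e]\le2\ep^M$. The hypotheses of the lemmas are verified inductively in (C)--(E).

{\em The cascade.} Divide $[0,\tau]$ into steps of length $h$, with $h^{200}$ comparable to $\nu(\zeta)$. The time-$h$ flow of a finite sum of smooth vector fields agrees, up to $O(h^{201})$, with a fixed finite composition of the flows of the summands, for times proportional to $h$ \cite{yo}. We apply this to $\partial_\zeta$ and the terms of (\ref{casc}), in the space $\mathcal Z$. The flow of a single term adds a multiple of one output, because a wave is unchanged when its own output is added to the path. So each step consists of adding $C_*$ outputs, with coefficients $O(C_*h)$.

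We run this scheme on an auxiliary path $\tilde A$. On $s\le-t_0/2$ it starts from $B$ and follows the scheme exactly. On $s>-t_0/2$ it is always set equal to $A$. Whenever the scheme adds a wave, we insert, with $L=1$, the growing wave of $A$ that has the same final $k$, final amplitude and sign. Passing to the next level changes $[e]$ and $\rho^{3c}\|\nabla^2u\|_\infty$ by a factor less than $2$, which Remark 2.2 allows.

For $\zeta\notin[\zeta_*,\tau-\zeta_*]$ we insert with $K=K_*$. At the other levels we insert with $K_0=Q^{30}$, and we apply Lemma \ref{newton} only to the part of $e$ in $s\ge2t_0$. The size of the remaining part is multiplied by at most $K_0^{18D}$ per insertion. It also receives at most $K_*^{-4D}$, because $\rho^{-c}$ is that small on $s\le2t_0$. When the resulting bound exceeds $K_*^{-3D}$, and at the end of this range of levels, we {\em clean}. That is, we apply Lemma \ref{newton} on $s\ge2t_0$ with $\Lambda=K_*^{D/2}$, which makes the total error at most $K_*^{-D}$, and then on all of $t\le0$ with $\Lambda=K_*^D$. Apart from the last one, successive cleanings are at least $\log K_*/(20\log K_0)$ insertions apart. So the cascade multiplies the unit of length by a number $r$ with
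$$\log(1/r)\le C_*\tau Q^{1/10}\log Q+C(K_*,\zeta_*).$$

{\em The two layers.} At level $\tau$ we insert two more waves, specified in (D), with $L$ large depending on $Q$. The first is inserted with $\log K=(C_*+2\sigma/(DM))\tau$. We then replace $G_\tau$ by $\rho^{-\sigma-C_0}$. This multiplies $[e]$ by at most $e^{\sigma\tau}$, and $\ep^M\le e^{-2\sigma\tau}$ compensates. The second is inserted with $K=K_*$. The logarithm of the total rescaling is now at most
\begin{equation}\label{cost}
\big(C_*Q^{1/10}\log Q+14\sigma/M\big)\tau+C(K_*,\zeta_*)\le\gamma\tau/2.
\end{equation}
A last application of Lemma \ref{newton} makes the total exactly $e^{\gamma\tau}$.

Let $w$ be the sum of everything added, and let $e^+$ be the final error, both in the original units. In the final units the pair is
$$\Psi(u,e)=(\cS(u+w),\ e^{-\tau}\cS e^+).$$
It is normalized, with $[e]\le K_*^{-D}$ for the weight $G_0$.

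\stp{(C) The invariant set.}
All the rescalings above are fixed in advance. Let $\zeta(x)$ be radial and piecewise linear in $\log|x|$, equal to $\zeta$ when $|x|$ is the unit of length at level $\zeta$, equal to $0$ for $|x|\ge1$ and to $\tau$ for $|x|\le r$. Then $|x||\nabla\zeta|\le CQ^{-1/10}$. Let $\chi$ pass linearly in $\log|x|$ from $1$ at $|x|=e^{-5\tau/2}r$ to $0$ at $|x|=e^{-3\tau/2}r$.

Let $\mathcal P(s)$ be $\tau$-periodic and equal to $\cA^\pm(s\mp t_0)$ on the windows $|s\mp t_0|\le t_1$. Between these two windows it equals $\cM(q_*)$, and on the rest of the period it equals $\cM(Q)$. Let $\nu_{\mathcal P}$ be $\nu_1/2$ on the windows and $Q^{-10}$ elsewhere, and put $\kappa(s)=2-e^{\min(s,0)/\tau}$.

Let $\mathcal X$ be the set of normalized pairs with $[e]\le K_*^{-D}$ that satisfy the following conditions for almost every $s$.
\begin{itemize}
\item[(a)] $|\cA(0,s)-\mathcal P(s)|\le\kappa\nu_{\mathcal P}$ for $s\le-t_0/2$, and $|\cA(0,s)-\cB(s)|\le\nu_0\min(1,e^{-s})$ for $s>-t_0/2$.
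\item[(b)] $|\cA(x,s)|\le\kappa C'_Q\min(1,e^{-s})$.
\item[(c)] For $n\ge1$ and $2t_0\le s\le\tau-2t_0$, the function $\cA_n=\cA(e^{n\gamma\tau}x,s-n\tau)$ satisfies, with $\kappa=\kappa(s-n\tau)$,
\begin{gather*}
|\cA_n-\cB(s-\zeta(x))|\le\kappa\ep_1\quad(|x|\ge e^{-3\tau}r),\qquad\dist(\cA_n,I_Q)\le\kappa Q^{-10}\quad(|x|\le e^{-\tau}r),\\
\|\chi\cA_n\|_{BMO}\le\kappa\ep_2.
\end{gather*}
\end{itemize}
Here $\ep_1=1/C_*$ is small, $C'_Q$ is large and $\ep_2$ is small. The last two depend only on $Q$, and they are fixed before $L$ and $t_0$.

The set $\mathcal X$ is convex and compact in the local weak-$*$ topology. To see that it is nonempty, take $e=0$ and $u=-\frac13\curl(x\times A(x,t)x)$, with a Fourier cut-off at frequency $\rho^5$. At the times in (c), give $A(x,t)$ the form $\cB(s-\zeta(x))+\chi(e^{3\tau/2}x)(Q-q_*)e_1\otimes e_2$, suitably scaled and smoothed in $\log|x|$. At other times give it the form $\mathcal P$ or $\cB$ from (a). The Hessian bound follows from (\ref{cost}) and $\gamma\gg c$.

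We next derive regularity. Consider a trajectory in the region where $\cA$ is within $3\ep_1$ of $\cB(s-\zeta(x))$. Along it, $s-\zeta(x)$ increases at a rate at least $\frac12$. So $\cA$ is first within $4q_*^{-10}$ of $\cM(q_*)$, then bounded for a time $C_*$, and finally of norm at most $1$. By Lemma \ref{shear}, up to factors $C_*$, solutions $b$ grow at a rate at most $\sigma_*+C$ and material vectors change at a rate at most $2$. In the inner region of (c), Lemma \ref{shear} gives the rates $\sigma+C$ and $2$, up to factors $C_Q$.

Cut the times in (c) into pieces of length $T_1$, with $e^{T_1/2}$ larger than these factors. On each piece a trajectory stays in one of the two regions. Lemma \ref{bmo} applies when $\ep_2$ is small, and it gives $\|U\|\le e^{(\sigma+C)T_1}$, since $|\cA|\le C_*\le\sigma$ on $\{\chi\le\frac12\}$. The rest of each period has length $4t_0$. By (b) it costs a factor that is independent of $\tau$, and hence less than $e^{\tau/2}$. Thus $u$ is $K_*$-regular with weight $G_0$.

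During the cascade we shall show in (E) that
\begin{equation}\label{cur}
|\cA(x,s)-\cB(s-\min(\zeta,\zeta(x)))|\le\tfrac12\ep_1\min(1,e^{\zeta-s})\qquad(s\ge2t_0).
\end{equation}
This implies $\|\cA(\cdot,s)\|_{BMO}\le C\ep_1$. The same argument with $\chi=1$ then shows that, at level $\zeta$, $u$ is $C_*$-regular on $s\ge2t_0$ and $K_*$-regular on all of $t\le0$, with weight $G_\zeta$. For $\zeta\ge\zeta_*$ it is also $K_0\rho'$-regular, because $\rho'\ge K_*$ when $s'\le2t_0$. After the first layer, (c) holds for $n=0$ as well, which gives $K_*$-regularity with the new weight. All these arguments tolerate the perturbations in Lemma \ref{newton}.

\stp{(D) The path at the origin.}
Lemma \ref{past} applies to every inserted wave, with $s_0$ shortly before the wave becomes active. Growth is at a rate at least $\sigma-C$ in each past period, outside a set of length $4t_0$, and at a rate at least $\sigma_*-C$ in the current one. After $s_0$ we use Gronwall's inequality, which costs $C_*$ for a cascade wave, $e^{C_*\tau}$ for the first layer and $K_*$ for the second. This gives the hypothesis on $b$ in Lemma \ref{packet}.

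For the cascade, $\tilde A$ follows (\ref{casc}) up to an error $C_*h(\nu+e^{-\zeta-t_0/2})$ per step, measured in $\mathcal Z$ at level $\zeta$. The term $h\nu$ accounts for the composition, for (\ref{pk}) and for the corrections of Lemma \ref{newton}. The other term is the difference, on $s>-t_0/2$, between the growing waves of $A$ and of $\tilde A$, which is bounded by Lemma \ref{shear}(iii). Put $\bar\nu(\zeta)=\nu(\zeta)+\nu_0e^{-\zeta/4}$. Lemma \ref{engine} and the continuity of $D_AO$ give $e^{-\zeta}\|\tilde A-\cT_\zeta B\|_\infty\le C_*\bar\nu(\zeta)$. Summing the increments in $\mathcal Z$, we find
\begin{equation}\label{track}
|\cA(0,s)-\cB(s-\zeta)|\le C_*\bar\nu(\min(s_+,\zeta))\min(1,e^{\zeta-s})\qquad(s>-t_0/2).
\end{equation}
In particular $\tilde A$ stays in the neighbourhood where $O$ is smooth, which closes this estimate.

We now specify the layers. Let $s_1=\tau-t_2$, where $t_2$ depends on $Q$ and is such that $|\cB(s)-\cM(q_*)|\le\nu_0e^{2(s+t_2)}$ for $s\le-t_2$. Let $Y$ be the material vector of the current path with $Y(s_1)=e_1$. The first layer is the growing wave with $k\cdot Y=0$ and with $k_2=k_3$ at $s=t_0$. We normalize it so that $b_1k_2$ there has the value it has for $\Gamma^+(0)$. The second layer is defined in the same way at $s=\tau-t_0$, using $\Gamma^-$. Adding the first output does not change $Y$.

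The direction $e_1$ attracts backward. So by (\ref{track}), the direction of $Y$ is within $C_*\nu_0$ of $e_1$ on $[0,s_1]$, and within $o(1)$ of $e_1$ on $|s-t_0|\le t_0/2$ and on $|s-\tau+t_0|\le t_0/2$. It follows that the first output is $\Gamma^+(s-t_0)+o(1)$ on every fixed interval around $t_0$.

To continue it, let $\tilde\omega$ be the vorticity of $A$ minus that of the incoming path. The defect is unchanged and $u(0,t)=0$, so
$$\tilde\omega'=(\cA-\beta J-I)\tilde\omega+d,\qquad\int_{t_0}^{s_1}(|d|+|\omega-\tilde\omega|)\,ds=o(1).$$
Indeed, $d$ consists of $(\cA-\cA^{\rm in})\omega^{\rm in}=O(C_Qe^{-s})$ and of the curls of the incoming and current errors at the origin.

Put $\theta=k\cdot\tilde\omega/|k|$ and $\varpi=a\tilde\omega+\varpi_h$, where $\varpi_h\perp e_3$. While $\theta$ is small, $\hat k$ is close to $e_2$, and $\theta$ decays at a rate close to $\delta$, with forcing $O(|d|)$. By (\ref{vort}), $\varpi_h$ also decays at a rate close to $\delta$, with forcing
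$$g=O\big(C_Q(|\theta|+|d|+|\omega-\tilde\omega|)|\varpi|\big),$$
and $|a'|\le C_Q(|\varpi_h|+|g|)$. We start these estimates at $t_0+t'$, and let first $t_0$ and then $t'$ tend to infinity. We conclude that, from $t_0+t'$ up to $s_1$,
\begin{equation}\label{left}
\hat k\parallel Y\times\omega+o(1)|Y|,\qquad\varpi=(Q/q_*-1)\omega+o(1).
\end{equation}
Since $b=\varpi\times k/|k|^2$, the new form is $\cM(Q)+O(C_*Q\nu_0)+o(1)$ there. It is $\cM(Q)+o(1)$ near $\tau-t_0$.

The same argument now applies to the second layer, because the non-normality of $\cM(Q)$ costs only a factor $Q^4$ and $\nu_0=Q^{-20}$. It gives $\Gamma^-(s-\tau+t_0)+o(1)$ near $\tau-t_0$, and afterwards (\ref{left}) with $q_*/Q-1$ and the new vorticity. So the two outputs cancel up to $o(1)$ on $[\tau-t_0/2,s_1]$. If $(k,b)$ is the first wave, then $(k,-b)$ is a wave of the path to which its output has been added. By continuous dependence over the remaining bounded range, the sum of the two outputs is $o(1)\min(1,e^{\tau-s})$ for all $s\ge\tau-t_0/2$.

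\stp{(E) $\Psi$ maps $\mathcal X$ to itself.}
By Lemma \ref{past} and (\ref{pk}), the total addition to $\cA$ is at most $C_Q\min(e^s,1,e^{\tau-s})$, with $C_Q$ independent of $t_0$ and of $C'_Q$. The shift by $\tau$ increases $\kappa$ by at least $\frac12e^{s/\tau}$ at every time $s\le0$. This absorbs the addition in (a) and (c) for $s\le-t_0/2$, and it gives (b) if $C'_Q$ is large. The rest of (a) follows from (\ref{track}) and (\ref{left}), since $\bar\nu=o(1)$ near the windows and near $\tau$.

To prove (\ref{cur}), let $|x|$ lie between the units of length before and after some insertion. By the Hessian bound, the field that existed two insertions earlier has, at $x$, the gradient it has at the origin, up to a relative error $O(\nu_0)$. The two adjacent insertions contribute $O(C_*h)$. Later ones contribute only their errors, because $f$ may be replaced by $0$ in (\ref{pk}), and these errors sum to $O(C_*\nu_0)$. The incoming field contributes $O(C'_Qe^{-s})=o(1)$ for $s\ge2t_0$. Together with (\ref{track}) this proves (\ref{cur}).

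The layers are inserted at scales below $e^{-3\tau}r$. So (\ref{cur}) gives the outer condition in (c) for the new period. For $|x|\le e^{-\tau}r$ and $2t_0\le s\le\tau-2t_0$, the Hessian bound and (\ref{pk}) show that $\cA$ is the form at the origin after the cascade, plus $f$ times the first output, plus $o(1)$. The other two conditions in (c) now follow from (\ref{left}) and (\ref{pk}) when $L$ is large.

\stp{(F) The solution.}
The map $\Psi$ is continuous. Indeed, weak-$*$ convergence in time with uniform spatial bounds makes the flows and the waves converge locally uniformly. The same holds for the solutions of the linear equations in Lemmas \ref{newton} and \ref{packet}, which are bounded, equicontinuous in time, and unique in their weighted classes. There are only finitely many operations. By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point $(u,e)$.

The defect of the fixed point is invariant under the scaling. So it equals the defect of $(\cS^nu,e^{-n\tau}\cS^ne)$ for every $n$. As $n\to\infty$, $\cS^nu$ and $e^{-n\tau}\curl\cS^ne$ tend to zero locally uniformly. Hence the defect vanishes, and $u=\sum_{n\ge1}\cS^nw$. Define
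$$v=\sum_{n\in\mathbb Z}\cS^nw=\lim_{n\to\infty}\cS^{-n}u.$$
With constants that may now depend on everything, and $\rho=1+|t|$, we have $\|\nabla w\|_\infty\le C\rho^{c-\sigma}$, and the spectrum of $w$ lies in $|\xi|\le C\rho^5$. Hence, locally uniformly in $t<0$,
$$\|\nabla^{j+1}\cS^{-n}w(t)\|_\infty\le Ce^{n\tau(1+j(\gamma+5)+c-\sigma)}\qquad(n\ge0).$$
The exponent is negative for $j\le N$, because $\sigma=(N+1)\gamma$ and $\gamma$ is large. The terms $\cS^nw$ with $n>0$ are summable too. So $\nabla^jv\in C((-\infty,0);C_0)$ for $1\le j\le N$, and $v=\cS v$. The errors $e^{n\tau}\cS^{-n}e$ tend to zero in the same way, so $v$ solves the vorticity equation.

Let $V$ be the profile of $v$. Its gradient tends to zero at infinity, uniformly in $s$. Along the trajectories of $\gamma y+V$ in the far field,
$$|y|'=(\gamma+O(|V|/|y|))|y|,\qquad|\Omega|'=(-1+O(|\nabla V|))|\Omega|.$$
This gives $\Omega=O(|y|^{-1/(2\gamma)})$. Since $\nabla\Omega$ is bounded, the Biot--Savart law gives $\nabla V=O(|y|^{-1/(2\gamma)}\log|y|)$. Both error terms are then integrable along trajectories, and so $\Omega=O(|y|^{-1/\gamma})$.

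Write $v$ by the Biot--Savart law, with the value of the kernel at $x=0$ subtracted, and put $\omega=\curl v$. The vorticity equation gives $\partial_tv=v\times\omega-\nabla\pi$. Here $\nabla\pi$ is the singular integral $\Pi(v\times\omega)$, normalized in the same way. It is continuous, because $v\times\omega$ is locally $C^1$ and $O(|x|^{1-1/\gamma})$. Thus $v$ is a classical solution of (E).

Finally, by (a), $|\Omega(0,s)|$ takes values near $q_*$ and near $Q$. It is periodic, and it never vanishes because $\nabla v(0,t)$ is an Euler path. $\square$

\section{Remarks on the MHD system}

Chae \cite[Theorem 3.1]{cha} also proved a Liouville theorem for time periodic profiles of the ideal magnetohydrodynamic system. For $-1<\alpha<0$ its decay hypothesis on the vorticity is again $\Omega=O(|y|^{-k})$ with $k>\alpha+1$. Our profiles, taken with zero magnetic field, solve that system. So for $\alpha\in(-1,\alpha_N)$ the hypothesis cannot be weakened to $k=\alpha+1$ there either. We do not know whether regular profiles with a nonzero magnetic field exist.

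\end{document}
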